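\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\CL}{\mu_{\mathrm{CL}}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Zlo}{Z_{\mathrm{lo}}}
\newcommand{\Zhi}{Z_{\mathrm{hi}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The optimal rate in Cohen-Lenstra universality]{Cokernels of random matrices approach the Cohen-Lenstra measure at the optimal rate}
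\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $p$, and let $A$ be an $n \times n$ matrix over $\Z_p$ whose entries are independent, not necessarily identically distributed, and lie in no residue class modulo $p$ with probability above $1-\alpha$. We prove that
\[
  \TV(\coker A, \CL) = O(n(1-\alpha)^n),
\]
where $\CL$ is the Cohen-Lenstra measure, provided that $1/(1-\alpha)$ stays away from the integers $2, 3, \ldots$. The estimate is uniform as $\alpha \to 0$ and is sharp up to the constant. At the excluded values it is false, and there we obtain the optimal exponential rate $(1-\alpha+o(1))^n$.
\end{abstract}

\maketitle

\section{Introduction}

Cohen and Lenstra \cite{CL84} proposed that, for odd $p$, the $p$-parts of the class groups of imaginary quadratic fields follow the probability measure
\[
  \CL(G) := \frac{1}{\abs{\Aut G}} \prod_{k=1}^\infty (1 - p^{-k})
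\]
on finite abelian $p$-groups. Friedman and Washington \cite{FW89} found the same measure, for every $p$, as the limiting law of the cokernel of a Haar random matrix over $\Z_p$. This limit is now known to be insensitive to the law of the entries. In this article we determine how quickly it is reached.

Let $0 < \alpha \leq 1 - 1/p$. A random variable $\xi \in \Z_p$ has \textbf{min-entropy at least $\alpha$}, or is $\alpha$-balanced, if
\[
  \PP(\xi \equiv t \bmod p) \leq 1 - \alpha \qquad \text{for every } t \in \F_p.
\]
For matrices with iid entries of this kind, the main theorem of Maples \cite{Map13} is the estimate $\PP(\coker A \cong G) = \CL(G) + O(e^{-c\alpha n})$ for each $G$, with an unspecified constant $c > 0$. We find the correct form of the error term. Our bound holds in total variation, and the entries may all have different laws.

\begin{theorem} \label{thm:main}
Let $p$ be a prime and $0 < \theta \leq 1/2$. Suppose that $1/(1-\alpha)$ is at distance at least $\theta$ from every integer greater than $1$. Let $A \in M(n,\Z_p)$ have independent entries with min-entropy at least $\alpha$. Then
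\[
  \TV(\coker A, \CL) \leq C n (1-\alpha)^n,
\]
where $C$ depends only on $p$ and $\theta$.
\end{theorem}

For example, a single constant $C = C(p)$ serves for all $n$ and all $\alpha \leq 1/3$. The condition on $\alpha$ can be dropped at an arbitrarily small cost in the exponent.

\begin{theorem} \label{thm:all}
Let $p$ be a prime, $0 < \eps < 1$ and $0 < \alpha \leq 1 - 1/p$. Let $A \in M(n,\Z_p)$ have independent entries with min-entropy at least $\alpha$. Then
\[
  \TV(\coker A, \CL) \leq C n (1-\alpha)^{(1-\eps)n},
\]
where $C$ depends only on $p$ and $\eps$.
\end{theorem}

Any statistic of the cokernel inherits these bounds. The cokernel modulo $p^k$ is one example. Two more are the corank modulo $p$, whose limiting law is computed in \cite{CL84}, and the event that the cokernel is infinite.

\begin{corollary} \label{cor:rank}
Let $\mathcal{E}$ be the upper bound in Theorem~\ref{thm:all}, or the one in Theorem~\ref{thm:main} when that theorem applies. Then $\PP(\det A = 0) \leq \mathcal{E}$, and for $0 \leq k \leq n$,
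\[
  \left| \PP(\rank (A \bmod p) = n-k) - p^{-k^2} \frac{\prod_{\ell > k} (1 - p^{-\ell})}{\prod_{\ell=1}^k (1 - p^{-\ell})} \right| \leq \mathcal{E}.
\]
\end{corollary}

Let us compare these results with earlier work. Wood \cite{Woo19} proved convergence to $\CL$ for independent entries and fixed $\alpha$ by the method of moments. The sharpest explicit rate that we know of is due to Lvov \cite{Lvo26}. For iid entries in the fixed ring $\Z/p^k\Z$, his theorem bounds the total variation distance from the uniform model by $O(\vartheta^n)$, for any $\vartheta$ exceeding the $\ell^2$ norm of the entry law modulo $p$. The constant depends on $k$, $\vartheta$ and the law. Theorem~\ref{thm:all} replaces the $\ell^2$ norm by the strictly smaller $\ell^\infty$ norm, and holds over $\Z_p$ itself. For uniform $0,1$ entries, this improves $2^{-n/2 + o(n)}$ to $2^{-n+o(n)}$. Lvov also treats other finite local rings, and Shen \cite{She26a} gives quantitative results for symmetric and alternating matrices; we do not consider those settings.

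When $\alpha$ tends to zero, convergence was proved for iid entries with $\alpha \geq n^{-1+\eps}$ by Nguyen and Wood \cite{NW22}. It was extended to $\alpha = c \log n/n$ with $c > 1$ by Lee \cite{Lee25} over $\F_p$ and by Jung, Lee and Yu \cite{JLY26} over $\Z_p$, and then to $\alpha n - \log n \to \infty$ by Shen \cite{She26b, She26c}. Theorem~\ref{thm:main} recovers this last threshold and supplies the rate $O(e^{-(\alpha n - \log n)})$.

The singularity bound in Corollary~\ref{cor:rank} contains Tikhomirov's estimate $(1/2+o(1))^n$ for uniform $0,1$ matrices \cite{Tik20}. For iid entries with a fixed finite support, exact asymptotics are known by work of Jain, Sah and Sawhney \cite{JSS21} and of Hu, Song and Wu \cite{HSW26}; see \cite{LT22} for sparse Bernoulli entries. For non-identically distributed entries in a fixed finite set, with atoms of size at most $1-\alpha$, Bourgain, Vu and Wood \cite{BVW10} obtained $(\sqrt{1-\alpha} + o(1))^n$. Corollary~\ref{cor:rank} removes the square root for integer entries that are balanced modulo a fixed prime, with no assumption on supports or moments.

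Neither theorem leaves much room for improvement. Let the entries equal $0$ with probability $1-\alpha$, and otherwise be uniform on $\{1, \ldots, p-1\}$. A zero column makes the cokernel infinite, so
\[
  \TV(\coker A, \CL) \geq 1 - \bigl(1 - (1-\alpha)^n\bigr)^n \geq \tfrac12 \min\bigl(1, n(1-\alpha)^n\bigr).
\]
Thus Theorem~\ref{thm:main} is sharp up to the constant, and the base $1-\alpha$ is optimal for every $\alpha$. If $1/(1-\alpha) = m$ is an integer, let the entries be uniform on $\{0, \ldots, m-1\}$. Two columns then coincide with probability $(1+o(1))\binom{n}{2}(1-\alpha)^n$, so the condition in Theorem~\ref{thm:main} cannot be omitted.

The proof compares the columns of $A$ with Haar random columns. Lvov and Shen \cite{Lvo26, She26a} exchange one column at a time, and in \cite{Lvo26} each exchange costs an $\ell^2$ norm. We carry the expansion to second order. Symmetry evaluates the first order terms. In the second order terms, M\"obius inversion produces a product of two discrepancies, and we pay only the square of the $\ell^2$ norm.

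To control these terms we need the columns to fall in a submodule $N \subseteq \Z_p^n$ with nearly the uniform probability, for indices as large as $n^{-1}(1-\alpha)^{-n}$. We sort submodules into types in the manner of \cite{Map13}, and show that the bad ones of each index are rarer than any prescribed exponential. Counting bad objects by choosing them at random is Tikhomirov's inversion of randomness \cite{Tik20}; see also \cite{FJLS21}. Separating typical from atypical columns is an idea from \cite{JSS21}, and high moments of the high frequency part of a Fourier expansion are used over $\R$ in \cite{HSW26}. In our setting such a moment counts kernel vectors of a tall random matrix. Most rows of that matrix serve to bound the size of its kernel, and the remaining rows eliminate each kernel vector with overwhelming probability. Passing to a larger submodule takes the place of the rounding arguments needed over $\R$, which is why no moment assumptions appear.

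Some questions are left open. Our constants depend on $p$, whereas those in \cite{Map13} are stated to be absolute, and we treat one prime at a time. When $1/(1-\alpha)$ is an integer we expect the bound $O(n^2(1-\alpha)^n)$, but we prove only the exponential rate.

\section{Notation} \label{sec:notation}

We put $\rho := 1 - \alpha$. The letters $c$ and $C$ denote positive constants that depend only on $p$ and $\theta$ and may differ between occurrences. The notations $f \lesssim g$ and $f = O(g)$ mean $\abs{f} \leq Cg$. The distance $\TV$ is the largest difference between the probabilities that two laws assign to a set of isomorphism classes of finitely generated $\Z_p$-modules. The columns of $A$ are $X_1, \ldots, X_n$, and $U_1, \ldots, U_n$ are Haar random vectors in $\Z_p^n$, independent of each other and of $A$.

We write $e(t) := \exp(2\pi i t)$, and $\|t\|$ for the distance from $t$ to $\Z$. For a finite abelian $p$-group $H$, let $r(H) := \dim_{\F_p} H/pH$, and let $\widehat H := \Hom(H, \R/\Z)$, written additively. The symbols $\PP_F$ and $\E_F$ refer to a uniformly random $F \in \Hom(\Z_p^n, H)$. Thus the images $Fe_1, \ldots, Fe_n$ of the standard basis vectors are independent and uniform in $H$. For $x^1, \ldots, x^s \in \Z_p^n$ and $\chi_1, \ldots, \chi_s \in \widehat H$, orthogonality of characters gives
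\begin{equation} \label{eq:orth}
  \E_F \prod_{\ell=1}^s e(\chi_\ell(Fx^\ell)) = \one\Bigl[\, \sum_{\ell=1}^s x_i^\ell \chi_\ell = 0 \text{ for all } i \Bigr].
\end{equation}

The \textbf{discrepancy} of the $j$th column with respect to $F$ is
\[
  Z_j(F) := \abs{H}\, \PP(FX_j = 0) - 1 = \sum_{\chi \neq 0} \E\, e(\chi(FX_j)),
\]
where $F$ is held fixed. If $F$ is surjective with kernel $N$, this depends only on $N$, and we also write $Z_j(N)$. Each submodule $N$ with $\Z_p^n/N \cong H$ is the kernel of exactly $\abs{\Aut H}$ of the $\abs{H}^n$ maps $F$.

\section{The column replacement process} \label{sec:replacement}

\subsection{Statement of the universality proposition}

Assume the hypotheses of Theorem~\ref{thm:main}, and set
\[
  m := \lfloor 1/\rho \rfloor, \qquad a := 1 - m\rho, \qquad \beta := m\rho^2 + a^2.
\]
We have $a/\rho = 1/\rho - m \leq 1 - \theta$. If $m = 1$ then $a = \alpha$, and if $m \geq 2$ then $a \geq \theta\rho \geq \theta/p$. Also $1/\rho \leq p - \theta$ and $\beta = \rho - a(\rho - a)$. Hence
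\begin{equation} \label{eq:params}
  \frac{\theta\alpha}{p} \leq a \leq \alpha, \qquad a \leq (1-\theta)\rho, \qquad p\rho \geq 1 + \frac{\theta}{p}, \qquad \beta \leq \rho(1 - \theta a).
\end{equation}
We will also use $\rho \geq e^{-p\alpha}$, which follows from $-\log\rho \leq \alpha/\rho$.

Call a random variable in $\Z_p$ \textbf{extremal} if it takes $m+1$ values that are distinct modulo $p$, of which $m$ have probability $\rho$ and one has probability $a$. The last is its \textbf{light} value.

Every law with min-entropy at least $\alpha$ is a mixture of extremal laws; for $\alpha \leq 1/2$ this is Lee's two-point reduction \cite[Lemma 2.1]{Lee25}. Indeed, a vertex of the polytope $\{w \in [0,\rho]^{\F_p} \mid \sum_t w_t = 1\}$ has at most one coordinate in $(0,\rho)$, so it is a permutation of $(\rho, \ldots, \rho, a, 0, \ldots, 0)$. We write the law modulo $p$ as a mixture of vertices, and independently choose a lift of each residue according to the conditional law on its class. Since $\TV$ is convex, we may assume from now on that \emph{all entries of $A$ are extremal}.

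Let
\[
  Q := \frac{1}{n\rho^n}.
\]
Our goal is the bound $\TV \lesssim 1/Q$, so we may assume that $Q$ exceeds any given constant. We have
\begin{equation} \label{eq:Q}
  Q \leq p^n, \qquad \log Q \leq p\alpha n, \qquad \log n \leq p\alpha n.
\end{equation}
In particular $n$ and $\alpha n$ also exceed any given constant. We use this without further comment.

Put $R := 2 + \lceil \sqrt{\log_p Q}\, \rceil$, so that $R \lesssim \sqrt{\alpha n}$. Let $\HH$ be the set of isomorphism classes of abelian $p$-groups with $\abs{H} \leq Q$ and $r(H) \leq R$. This class is closed under quotients. There are at most $2^\ell$ abelian groups of order $p^\ell$, so $\abs{\HH} \leq 2Q$. A submodule $N \subseteq \Z_p^n$ is \textbf{admissible} if $\Z_p^n/N \in \HH$.

For $1 \leq j < k \leq n$, let $W_{jk}$ be the submodule spanned by the $n-2$ vectors
\[
  U_i \quad (i < k,\ i \neq j) \qquad \text{and} \qquad X_i \quad (i > k).
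\]
By independence, if $\Z_p^n/N \cong H$ is finite then
\begin{equation} \label{eq:contain}
  \PP(W_{jk} \subseteq N) = \abs{H}^{-(n-2)} \prod_{i > k} (1 + Z_i(N)).
\end{equation}

Given a constant $K$, call an admissible $N$ \textbf{saturated} if $Z_i(N) \leq K/n$ for all $i$. The main technical result is that we rarely meet any other kind of submodule.

\begin{proposition} \label{prop:universality}
There is a constant $K = K(p,\theta)$ with the following property. Let $B_{jk}$ be the event that $W_{jk}$ lies in an admissible submodule which is not saturated. Then
\[
  \sum_{j < k} \PP(B_{jk}) \lesssim n\rho^n.
\]
\end{proposition}

We prove this in Section~\ref{sec:universality}. In the rest of the present section we deduce the two theorems from it.

\subsection{Sums over groups}

\begin{lemma} \label{lem:groups}
For all $\ell, r \geq 0$,
\[
  \sum_{\abs{H} = p^\ell,\ r(H) = r} \frac{1}{\abs{\Aut H}} \lesssim p^{-\ell - r^2 + 2r}.
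\]
\end{lemma}

\begin{proof}
Let $r = d_1 \geq d_2 \geq \cdots$ be the column lengths of the Young diagram of $H$, so that $\sum_i d_i = \ell$. By \cite[Chapter II, (1.6)]{Mac95},
\[
  \abs{\Aut H} = p^{\sum_i d_i^2} \prod_{i \geq 1} \prod_{j=1}^{d_i - d_{i+1}} (1 - p^{-j}).
\]
The double product has $r$ factors, each at least $1/p$. Therefore
\[
  \abs{\Aut H}^{-1} \leq p^{-\ell - r^2 + 2r} \prod_{i \geq 2} p^{-d_i(d_i - 1)}.
\]
Given $\ell$ and $r$, the group is determined by those $d_i$ with $i \geq 2$ and $d_i \geq 2$. So the last product sums to at most $\prod_{d \geq 2} (1 - p^{-d(d-1)})^{-1} \lesssim 1$.
\end{proof}

Let $\mathcal{G}$ be the set of groups with $\abs{G} \leq Q/p^2$ and $r(G) \leq R - 2$. Summing the lemma, and using $(R-2)^2 \geq \log_p Q$, we get
\begin{equation} \label{eq:sums}
  1 - \CL(\mathcal{G}) \lesssim \frac1Q, \qquad \sum_{\abs{H} = p^\ell} \frac{p^{2r(H)}}{\abs{\Aut H}} \lesssim p^{-\ell}.
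\end{equation}

Let $U$ be the matrix with columns $U_1, \ldots, U_n$. The formula of Friedman and Washington \cite{FW89} states that, for $r = r(G) \leq n$,
\[
  \PP(\coker U \cong G) = \frac{1}{\abs{\Aut G}} \prod_{i=1}^n (1 - p^{-i}) \prod_{i = n-r+1}^n (1 - p^{-i}).
\]
Hence $\PP(\coker U \cong G) \geq (1 - p^{r(G) - n})\CL(G)$ for every $G$. By \eqref{eq:sums}, every set $E$ of finite groups satisfies
\begin{equation} \label{eq:haar}
  \CL(E) - \PP(\coker U \in E) \leq C p^{-n}.
\end{equation}

\subsection{The last two columns}

The next lemma describes how the cokernel depends on two of the columns, using only membership in submodules.

\begin{lemma} \label{lem:mobius}
Let $E \subseteq \mathcal{G}$, and let $W \subseteq \Z_p^n$ be a submodule. There are numbers $\gamma_W(N)$, indexed by the admissible $N \supseteq W$, with $\abs{\gamma_W(N)} \leq p^{2r(\Z_p^n/N) + 1}$, such that for all $x, y \in \Z_p^n$,
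\[
  \one\bigl[\Z_p^n/(W + \langle x, y \rangle) \in E\bigr] = \sum_N \gamma_W(N) \one_N(x) \one_N(y).
\]
\end{lemma}

\begin{proof}
The left side is the sum of $\one[W + \langle x,y \rangle = L]$ over those $L \supseteq W$ for which $\Z_p^n/L \in E$ and $L/W$ can be generated by two elements. For such $L$, the vector space $L/(pL + W)$ has dimension at most $2$. By Nakayama's lemma, $W + \langle x,y \rangle = L$ if and only if $x$ and $y$ lie in $L$ and span this space. M\"obius inversion over its subspaces gives
\[
  \one[W + \langle x,y \rangle = L] = \sum_{pL + W \subseteq N \subseteq L} \mu(N,L) \one_N(x) \one_N(y),
\]
where $\mu(N,L)$ equals $1$, $-1$ or $p$ when $[L:N]$ equals $1$, $p$ or $p^2$, respectively. Each $N$ that occurs is admissible, by the definition of $\mathcal{G}$. If $H = \Z_p^n/N$, then $L/N$ is generated by two elements of the $p$-torsion subgroup of $H$. So a given $N$ arises from at most $p^{2r(H)}$ choices of $L$.
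\end{proof}

\subsection{Variance bounds}

\begin{lemma} \label{lem:variance}
For every finite abelian $p$-group $H$ and every $j$,
\[
  \E_F Z_j(F)^2 \lesssim \abs{H}^2 \rho^{2n} + \abs{H} \beta^n.
\]
\end{lemma}

\begin{proof}
Let $X$ and $X'$ be independent copies of $X_j$. By \eqref{eq:orth}, the left side is the expected number of pairs of non-zero characters $\chi, \chi'$ such that $X_i\chi + X_i'\chi' = 0$ for all $i$. The event $X \equiv X' \equiv 0 \bmod p$ has probability at most $\rho^{2n}$, which accounts for the first term.

Outside this event we may assume by symmetry that $X \not\equiv 0$. Then $\chi'$ determines $\chi$, so there are at most $\abs{H}$ pairs. Suppose that there is at least one. Then $X' \neq 0$, and we can write $X' = p^b Y$ with $Y \not\equiv 0$. Both $X$ and $Y$ have a unit coordinate, so $\chi$ and $p^b\chi'$ generate the same subgroup. Thus $p^b\chi' = -u\chi$ for a unit $u$. We get $(X_i - uY_i)\chi = 0$ for all $i$, and so $X \equiv uY \bmod p$.

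There are $p-1$ choices of $u$ modulo $p$. For each, the case $b = 0$ has probability at most $\beta^n$, since $\PP(X_i \equiv uX_i') \leq \beta$ by the Cauchy-Schwarz inequality. The case $b \geq 1$ requires $X' \equiv 0$ and then prescribes $X$ modulo $p$, so it has probability at most $\rho^{2n} \leq \beta^n$.
\end{proof}

We now prove the theorems, assuming Proposition~\ref{prop:universality}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The distance $\TV(\coker A, \CL)$ is the sum, over finite $G$, of the positive parts of $\CL(G) - \PP(\coker A \cong G)$. By \eqref{eq:sums} and \eqref{eq:haar}, it is enough to show that
\begin{equation} \label{eq:goal}
  \PP(\coker A \in E) - \PP(\coker U \in E) = O(n\rho^n) \qquad \text{for all } E \subseteq \mathcal{G}.
\end{equation}

Let $\lambda$ be Haar measure on $\Z_p^n$, and write the law of $X_i$ as $\lambda + D_i$. Expand the product measure $\bigotimes_i (\lambda + D_i)$. The term with no factor $D_i$ is the law of $U$. Keep the terms with one such factor separate, and group all others according to the first two positions $j < k$ at which one occurs. The left side of \eqref{eq:goal} becomes
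\[
  \sum_j \int f \, dD_j + \sum_{j < k} \E\, \Delta_{jk},
\]
where $f(x) := \PP(\Z_p^n/\langle x, U_2, \ldots, U_n \rangle \in E)$ and
\[
  \Delta_{jk} := \iint \one\bigl[\Z_p^n/(W_{jk} + \langle x,y \rangle) \in E\bigr] \, dD_j(x) \, dD_k(y).
\]

The group $\mathrm{GL}_n(\Z_p)$ preserves $\lambda$ and acts transitively on $\Z_p^n \setminus p\Z_p^n$. So $f$ is constant on that set, and $\abs{\int f \, dD_j} \leq \rho^n + p^{-n}$. The first sum is therefore $O(n\rho^n)$.

We always have $\abs{\Delta_{jk}} \leq 4$. By Proposition~\ref{prop:universality}, the events $B_{jk}$ contribute $O(n\rho^n)$ to the second sum. Since $D_j(N) = Z_j(N)/[\Z_p^n : N]$, Lemma~\ref{lem:mobius} gives
\[
  \Delta_{jk} = \sum_{N \supseteq W_{jk}} \gamma_{W_{jk}}(N) \frac{Z_j(N) Z_k(N)}{[\Z_p^n : N]^2},
\]
with the sum over admissible $N$. Outside $B_{jk}$, every $N$ in this sum is saturated. A fixed saturated $N$ with quotient $H$ has $\PP(W_{jk} \subseteq N) \leq e^K \abs{H}^{-(n-2)}$ by \eqref{eq:contain}. Passing from submodules to maps, we obtain
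\[
  \E\bigl[\abs{\Delta_{jk}} \one_{B_{jk}^c}\bigr] \leq e^K \sum_{H \in \HH} \frac{p^{2r(H)+1}}{\abs{\Aut H}} \E_F \abs{Z_j(F) Z_k(F)}.
\]
By the Cauchy-Schwarz inequality, Lemma~\ref{lem:variance} and \eqref{eq:sums}, this is
\[
  \lesssim \sum_{p^\ell \leq Q} (p^\ell \rho^{2n} + \beta^n) \lesssim Q\rho^{2n} + \beta^n \log Q.
\]
There are fewer than $n^2$ pairs $j < k$, and $n^2 Q\rho^{2n} = n\rho^n$. It remains to check that $n^2\beta^n \log Q \lesssim n\rho^n$.

If $\alpha^2 n \leq 1$, then $m = 1$ and $\beta^n = (\rho^2 + \alpha^2)^n \lesssim \rho^{2n}$, so the claim follows from $\log Q \leq Q$. Otherwise $\alpha n > \sqrt n$, and \eqref{eq:params} gives $\beta^n \leq \rho^n e^{-c\sqrt n}$. The claim then follows from $\log Q \lesssim n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Choose $0 < \theta \leq 1/2$ with $(2+\theta)^{1-\eps} \leq 2 - \theta$. By monotonicity, $(\ell + \theta)^{1-\eps} \leq \ell - \theta$ for all $\ell \geq 2$. If Theorem~\ref{thm:main} applies with this $\theta$, we are done. If not, then $\abs{1/\rho - \ell} < \theta$ for some integer $\ell \geq 2$. Define $\alpha'$ by $1/(1-\alpha') = \ell - \theta$. Then $0 < \alpha' < \alpha$, so the entries have min-entropy at least $\alpha'$, and Theorem~\ref{thm:main} applies to $\alpha'$. Finally, $1 - \alpha' \leq (\ell + \theta)^{-(1-\eps)} \leq \rho^{1-\eps}$.
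\end{proof}

\section{Universality for admissible submodules} \label{sec:universality}

\subsection{Types of submodules}

We will choose constants $\delta$, then $K_0$ and $c_0$, all depending only on $p$ and $\theta$. Put
\[
  \tau := K_0/n + e^{-c_0\alpha n}, \qquad K := K_0 + e^3.
\]
Borrowing the terms of \cite{Map13}, with different thresholds, we observe that an admissible submodule $N$ which is not saturated has one of the following types.
\begin{description}
  \item[sparse] Some non-zero $w \in \F_p^n$ with at most $\delta n$ non-zero coordinates is orthogonal to $N$ modulo $p$. These submodules produce the main term $n\rho^n$; see Section~\ref{sec:sparse}.
  \item[unsaturated] $N$ is not sparse, and $\max_i Z_i(N) > \tau$. These are treated in Sections~\ref{sec:unsat} and~\ref{sec:counting}.
  \item[semi-saturated] $N$ is not sparse, and $K/n < \max_i Z_i(N) \leq \tau$. These exist only when $\alpha n \lesssim \log n$, and are treated in Section~\ref{sec:semisat}.
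\end{description}
Proposition~\ref{prop:universality} is the sum of the estimates \eqref{eq:sparse}, \eqref{eq:unsat} and \eqref{eq:semisat} below, the last two being summed over $j < k$.

Following Wood \cite{Woo19}, call $F \in \Hom(\Z_p^n, H)$ a \textbf{code} if every non-zero $\chi \in \widehat H$ has $\chi(Fe_i) \neq 0$ for more than $\delta n$ indices $i$. If $F$ is surjective and its kernel is not sparse, then $F$ is a code. For if some $\chi$ violated the condition, so would a multiple $\chi'$ of order $p$, and $\chi' \circ F$ would define a vector $w$ as above.

\subsection{Analytic and combinatorial tools}

The first bound in the next lemma is Odlyzko's \cite{Odl88}. The second shows that vectors with many light coordinates are less concentrated.

\begin{lemma} \label{lem:odlyzko}
Let $Y \in \Z_p^\ell$ have independent extremal coordinates, and let $L(Y)$ be the number of coordinates that take their light value. If $V \subseteq \F_p^\ell$ is a subspace of dimension at most $s$ and $x \geq 0$, then
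\[
  \PP(Y \bmod p \in V) \leq \rho^{\ell - s}, \qquad \PP(Y \bmod p \in V,\ L(Y) \geq x) \leq e^{-\theta x + as} \rho^{\ell - s}.
\]
\end{lemma}

\begin{proof}
Let $1 \leq \omega \leq 1/(1-\theta)$. Then $\omega \leq 2$, and $\omega a \leq \rho$ by \eqref{eq:params}. Choose $\dim V$ coordinates that determine the elements of $V$, and condition on those coordinates of $Y$. Each other coordinate must then lie in a prescribed residue class. If light values are given the weight $\omega$, every class has weighted mass at most $\rho$. Hence
\[
  \E\bigl[\omega^{L(Y)} \one[Y \bmod p \in V]\bigr] \leq (1 + a(\omega - 1))^s \rho^{\ell - s}.
\]
Take $\omega = 1$ for the first bound. For the second, take $\omega = 1/(1-\theta) \geq e^\theta$ and apply Markov's inequality.
\end{proof}

Next we bound Fourier coefficients. Let $\xi$ be extremal, and let the unit $u$ be its light value minus one of its other values. For $\abs{z} = 1$ we have $\abs{\rho + az}^2 = (\rho + a)^2 - 2\rho a(1 - \operatorname{Re} z)$. As $\rho + a \leq 1$, this gives $\abs{\rho + az} \leq \rho + a - \rho a(1 - \operatorname{Re} z)$. The remaining values of $\xi$ have total probability $1 - \rho - a$. So for $v \in H$ and $\chi \in \widehat H$,
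\begin{equation} \label{eq:fourier}
  \abs{\E\, e(\chi(\xi v))} \leq \exp\bigl(-\rho a(1 - \cos 2\pi\chi(uv))\bigr) \leq \exp\bigl(-8\rho a \|\chi(uv)\|^2\bigr).
\end{equation}
The method of Hal\'asz \cite{Hal77} now gives a Littlewood-Offord inequality.

\begin{lemma} \label{lem:LO}
Let $\xi_1, \ldots, \xi_s$ be iid extremal variables, and let $\chi_1, \ldots, \chi_s \in \widehat H$ all have order greater than $q$. Then
\[
  \PP(\xi_1\chi_1 + \cdots + \xi_s\chi_s = 0) \leq q^{-1} + (\rho as)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The probability is the average over $v \in H$ of $\prod_\ell \E\, e(\chi_\ell(\xi_\ell v))$. By \eqref{eq:fourier} and H\"older's inequality, it is at most the maximum over $\ell$ of the average of $\exp(-8\rho as\|\chi_\ell(uv)\|^2)$. If $\chi_\ell$ has order $q'$, then $\chi_\ell(uv)$ is uniform on $\frac{1}{q'}\Z/\Z$. That average is therefore at most
\[
  \frac{1}{q'} + \int_\R e^{-8\rho as y^2} \, dy = \frac{1}{q'} + \sqrt{\frac{\pi}{8\rho as}}. \qedhere
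\]
\end{proof}

\subsection{Sparse submodules} \label{sec:sparse}

We show that, for a suitable $\delta$,
\begin{equation} \label{eq:sparse}
  \sum_{j < k} \PP(W_{jk} \text{ lies in a sparse submodule}) \lesssim n\rho^n.
\end{equation}

Let $\pi_s$ be the largest probability with which a sum of $s$ independent extremal variables, with unit coefficients, can lie in a given class modulo $p$. The sequence $\pi_s$ is non-increasing. We have $\pi_1 = \rho$, and $\pi_2 \leq \beta \leq \rho(1 - \theta a)$ by the Cauchy-Schwarz inequality.

Suppose that $s \geq 2$ and $\alpha s \leq 1/4$, so that $m = 1$ and $a = \alpha$. Let $t_0$ be the class of the sum when no summand is light. The sum is not in $t_0$ when exactly one summand is light, and every class other than $t_0$ has probability at most $\alpha s$. Therefore
\begin{equation} \label{eq:pis}
  \pi_s \leq 1 - \alpha s(1-\alpha)^{s-1} \leq 1 - \alpha s + \alpha^2 s^2 \leq \rho(1 - \alpha s/4).
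\end{equation}
If $\alpha \leq 1/8$, we use \eqref{eq:pis} up to $s = \lfloor 1/(4\alpha) \rfloor$ and monotonicity afterwards. If $\alpha > 1/8$, we use $\pi_s \leq \pi_2$. In both cases $\pi_s \leq \rho \exp(-c_1 \min(\alpha s, 1))$ for all $s \geq 2$, with a constant $c_1 > 0$. Define
\[
  \sigma_s := \begin{cases}
    \rho, & s = 1, \\
    \exp(-\alpha s + \alpha^2 s^2), & 2 \leq s \leq 1/(\alpha^2 n), \\
    \rho\exp(-c_1 \min(\alpha s, 1)), & \text{otherwise.}
  \end{cases}
\]
In the middle range $\alpha s \leq 1/(\alpha n) \leq 1/4$, so $\pi_s \leq \sigma_s$ for all $s$. By \eqref{eq:params}, after decreasing $c_1$ we also have $p\sigma_s \geq 1 + c$ for all $s$.

A vector $w$ with $s$ non-zero coordinates is orthogonal to $W_{jk}$ modulo $p$ with probability at most
\[
  p^{-(k-2)} \sigma_s^{n-k} \leq p^2 \sigma_s^n (1 + c)^{-(k-2)}.
\]
Because of the geometric decay in $k$, the sum of this bound over all $j < k$ is $O(\sigma_s^n)$. There are at most $(enp/s)^s$ such vectors, so it suffices to prove that
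\[
  \sum_{1 \leq s \leq \delta n} (enp/s)^s \sigma_s^n \lesssim n\rho^n.
\]
The term $s = 1$ is $enp\rho^n$. The other terms fall into three ranges.

If $2 \leq s \leq 1/(\alpha^2 n)$, the term is at most $(e^2 p\, ne^{-\alpha n}/s)^s$. This range is empty unless $\alpha^2 n \leq 1$, in which case $ne^{-\alpha n} \lesssim n\rho^n \leq 1$. These terms therefore sum to $O(n\rho^n)$.

If $s \geq 2$ and $1/(\alpha^2 n) < s \leq 1/\alpha$, then $n/s < (\alpha n)^2$. The term is at most
\[
  \rho^n \bigl(ep(\alpha n)^2 e^{-c_1\alpha n}\bigr)^s \leq 2^{-s}\rho^n.
\]

If $1/\alpha < s \leq \delta n$, the term is at most $\rho^n (ep/\delta)^{\delta n} e^{-c_1 n}$. We fix $\delta \in (0,1)$ so small that $(ep/\delta)^\delta \leq e^{c_1}$. Each of these terms is then at most $\rho^n$, and \eqref{eq:sparse} follows.

\subsection{Unsaturated submodules} \label{sec:unsat}

The following lemma, proved in Section~\ref{sec:counting}, shows that unsaturated submodules are very rare.

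\begin{lemma} \label{lem:counting}
For each $M > 0$ there are $K_0, c_0 > 0$, depending only on $p$, $\theta$ and $M$, such that the following holds when $Q$ is large enough in terms of the same parameters. For every $H \in \HH$ and every $j$,
\[
  \PP_F\bigl(F \text{ is a code and } Z_j(F) > K_0/n + e^{-c_0\alpha n}\bigr) \leq 2e^{-Mn}.
\]
\end{lemma}

We fix $K_0$ and $c_0$ by taking $M = 7\log p$. We may assume that $\tau \leq 1$. By the lemma, at most $2np^{-7n}\abs{H}^n$ unsaturated submodules have quotient $H$.

A direct union bound is not enough, since a very unsaturated submodule may contain $W_{jk}$ with large probability. However, if $W_{jk}$ lies in an unsaturated submodule, then it lies in one that is maximal under inclusion. Let $N$ be a maximal unsaturated submodule, with quotient $H$. Then $H \neq 0$, since $Z_i(\Z_p^n) = 0$. Choose $N' \supset N$ with $[N' : N] = p$. This submodule is admissible and not sparse, so maximality gives $Z_i(N') \leq \tau \leq 1$ for all $i$. Thus
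\[
  \PP(X_i \in N) \leq \PP(X_i \in N') \leq 2p/\abs{H},
\]
and so $\PP(W_{jk} \subseteq N) \leq (2p/\abs{H})^{n-2}$. Summing over maximal $N$, and using $\abs{\HH} \leq 2Q$, $Q \leq p^n$ and $\rho \geq 1/p$, we obtain
\begin{equation} \label{eq:unsat}
  \PP(W_{jk} \text{ lies in an unsaturated submodule}) \leq 4nQ^3 (2p)^n p^{-7n} \leq \rho^n/n^2.
\end{equation}

\subsection{Counting lemma} \label{sec:counting}

\begin{proof}[Proof of Lemma~\ref{lem:counting}]
In this proof the constants may also depend on $M$. Write $X = X_j$, and recall that $\abs{H}\rho^n \leq 1/n$.

Let $\kappa := \theta^2/(16p^2)$, $h := \lceil \kappa n \rceil$ and $I := \{1, \ldots, n-h\}$. Then $\abs{I} \geq n/2$, and \eqref{eq:params} gives
\begin{equation} \label{eq:h}
  p\alpha h \leq \theta an/8.
\end{equation}
Call $X$ \textbf{typical} if at least $an/4$ of its coordinates in $I$ are light, and let $T$ denote this event. Chernoff's bound gives $\PP(T^c) \leq e^{-an/16}$.

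Choose a power $q$ of $p$ and a number $S \geq 1$, both constants, with $q^{-1} + (p/S)^{1/2} \leq e^{-(M+2)/\kappa}$. Let $s$ be the least even integer with $as \geq S$. Then $\alpha s \lesssim 1$, so $s \leq n$, and
\begin{equation} \label{eq:eta}
  \eta := q^{-1} + (\rho as)^{-1/2} \quad \text{satisfies} \quad \eta^h \leq e^{-(M+2)n}.
\end{equation}

Put $t(F) := \PP(FX = 0,\ T^c)$. Fourier inversion on the event $T$ gives
\begin{equation} \label{eq:split}
  Z_j(F) \leq \abs{H}\, t(F) + \Zlo(F) + \Zhi(F).
\end{equation}
Here $\Zlo$ is the sum of $\E[e(\chi(FX))\one_T]$ over the non-zero $\chi$ of order at most $q$, and $\Zhi$ is the sum over the $\chi$ of order greater than $q$. Both sums are real, since they are taken over sets closed under negation. We bound the three terms in turn.

\smallskip
\emph{Atypical columns.} Let $d := \lceil 32M/a \rceil$, and let $X^1, \ldots, X^d$ be independent copies of $X$. For fixed $F$, let $P(F)$ be the probability that they all lie in $\ker F$, that none is typical, and that they are linearly independent modulo $p$. Revealing them one at a time and applying Lemma~\ref{lem:odlyzko}, we find
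\[
  P(F) \geq \max\bigl(t(F) - \rho^{n-d},\, 0\bigr)^d.
\]
On the other hand, a random $F$ sends $d$ vectors that are linearly independent modulo $p$ to a uniform element of $H^d$. Hence $\E_F P(F) \leq (e^{-an/16}/\abs{H})^d$. By Markov's inequality, outside a set of $F$ of probability at most $e^{-and/32} \leq e^{-Mn}$ we have
\begin{equation} \label{eq:atyp}
  \abs{H}\, t(F) \leq \abs{H}\rho^{n-d} + e^{-an/32} \leq K_0/n + e^{-an/32}.
\end{equation}
In the last step $K_0$ is a constant, because $\rho^{-d} \leq e^{p\alpha d}$ and $\alpha d \lesssim 1$.

\smallskip
\emph{Characters of low order.} Suppose that $F$ is a code and that $\chi \neq 0$ has order at most $q$. For more than $\delta n$ indices $i$ we have $\|\chi(uFe_i)\| \geq 1/q$ for every unit $u$. By \eqref{eq:fourier},
\[
  \abs{\E[e(\chi(FX))\one_T]} \leq \abs{\E\, e(\chi(FX))} + \PP(T^c) \leq e^{-8\rho a\delta n/q^2} + e^{-an/16}.
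\]
There are at most $q^R \leq e^{C\sqrt{\alpha n}}$ such characters. So every code satisfies
\begin{equation} \label{eq:low}
  \abs{\Zlo(F)} \leq e^{-c\alpha n}.
\end{equation}

\smallskip
\emph{Characters of high order.} Let $X^1, \ldots, X^s$ be independent copies of $X$, and let $T^*$ be the event that all of them are typical. By \eqref{eq:orth},
\[
  \E_F \Zhi(F)^s = \sum_{\chi_1, \ldots, \chi_s} \PP\Bigl(T^* \text{ and } \sum_{\ell=1}^s X_i^\ell \chi_\ell = 0 \text{ for all } i\Bigr),
\]
where each $\chi_\ell$ ranges over the characters of order greater than $q$. The event $T^*$ depends only on the coordinates in $I$. The $h$ equations with $i \notin I$ are independent of those coordinates and of each other, and each has probability at most $\eta$ by Lemma~\ref{lem:LO}.

After extracting the factor $\eta^h$, we extend the sum to all of $\widehat H^s$. It then counts the solutions in $\widehat H^s$ of the linear system with matrix $Y = (X_i^\ell)_{i \in I,\, \ell \leq s}$. By the Smith normal form, there are at most $\abs{H}^{s - \rank \overline Y}$ solutions, where $\overline Y$ is the reduction of $Y$ modulo $p$. Thus
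\begin{equation} \label{eq:moment}
  \E_F \Zhi(F)^s \leq \eta^h \, \E\bigl[\one_{T^*} \abs{H}^{s - \rank \overline Y}\bigr].
\end{equation}

The exponent $s - \rank \overline Y$ is the number of columns of $\overline Y$ that lie in the span of the preceding ones. Condition on the first $\ell - 1$ columns. By Lemma~\ref{lem:odlyzko}, the probability that $X^\ell$ is typical and the $\ell$th column lies in their span is at most
\[
  e^{-\theta an/4 + as}\rho^{n-h-s} \leq \rho^n \exp\bigl(-\theta an/4 + as + p\alpha h + p\alpha s\bigr) \leq \rho^n.
\]
The last step uses \eqref{eq:h}, the bound $\alpha s \lesssim 1$, and the fact that $an$ is large. It follows that the expectation on the right of \eqref{eq:moment} is at most $(1 + \abs{H}\rho^n)^s \leq (1 + 1/n)^n \leq e$. Since $s$ is even, Markov's inequality and \eqref{eq:eta} give
\begin{equation} \label{eq:high}
  \PP_F\bigl(\abs{\Zhi(F)} > e^{-n/s}\bigr) \leq e^{n+1}\eta^h \leq e^{-Mn}.
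\end{equation}

\smallskip
Finally, $n/s \geq c\alpha n$. Inserting \eqref{eq:atyp}, \eqref{eq:low} and \eqref{eq:high} into \eqref{eq:split} proves the lemma, for a small enough $c_0$.
\end{proof}

\subsection{Semi-saturated submodules} \label{sec:semisat}

If $e^{-c_0\alpha n} \leq 1/n$, then $\tau \leq K/n$ and there are no semi-saturated submodules. We may therefore assume that $\alpha n \leq c_0^{-1}\log n$. Then $\alpha^2 n \leq 1$, $m = 1$ and $a = \alpha$. Moreover $Q \leq \rho^{-n} \leq n^C$. The lower bound for $\alpha n$ in \eqref{eq:Q} gives $n\tau \leq n^{1-c}$.

Fix $H \in \HH$. Let $u_{i\ell}$ be the unit attached to the $i$th coordinate of $X_\ell$ as in \eqref{eq:fourier}. For $\chi \neq 0$ put
\[
  S_{\ell,\chi}(F) := \sum_{i=1}^n \cos 2\pi\chi(u_{i\ell}Fe_i).
\]
For random $F$ the summands are independent, have mean zero, and lie in $[-1,1]$. Hoeffding's inequality gives
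\[
  \PP_F\bigl(S_{\ell,\chi}(F) > 1/\alpha\bigr) \leq \exp\Bigl(-\frac{1}{2\alpha^2 n}\Bigr) \leq \exp\Bigl(-\frac{cn}{\log^2 n}\Bigr).
\]
If instead $S_{\ell,\chi}(F) \leq 1/\alpha$, then by \eqref{eq:fourier},
\[
  \abs{\E\, e(\chi(FX_\ell))} \leq \exp\bigl(-\rho\alpha(n - 1/\alpha)\bigr) \leq e^{2 - \alpha n} \leq e^3\rho^n,
\]
where we used $\rho^n \geq e^{-\alpha n - \alpha^2 n}$. When this holds for all $\ell$ and all $\chi \neq 0$, we get $Z_\ell(F) \leq e^3\abs{H}\rho^n \leq K/n$ for every $\ell$.

Consequently at most $nQ\exp(-cn/\log^2 n)\abs{H}^n$ semi-saturated submodules have quotient $H$. By \eqref{eq:contain}, each contains $W_{jk}$ with probability at most $e^{n\tau}\abs{H}^{-(n-2)}$. Summing over $H \in \HH$, we conclude that
\begin{equation} \label{eq:semisat}
  \PP(W_{jk} \text{ lies in a semi-saturated submodule}) \leq 2nQ^4 \exp\Bigl(n\tau - \frac{cn}{\log^2 n}\Bigr) \leq \frac{\rho^n}{n^2}.
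\end{equation}
This completes the proof of Proposition~\ref{prop:universality}. \qed

\end{document}
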